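\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gr}{\operatorname{gr}}

\title{Duality and regularity properties of noetherian Artin--Schelter regular algebras of dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every noetherian Artin--Schelter regular algebra of dimension four generated in degree one, over any field, is Auslander regular and Cohen--Macaulay. The same holds with generators of arbitrary degrees if the Gelfand--Kirillov dimension is at most four. Both statements follow from a theorem on Gorenstein factor rings of regular algebras, which also applies to regular algebras of dimension $d$ and Gelfand--Kirillov dimension $d$ having a regular normal sequence of length $d-4$. No classification is used. The proof combines the biduality spectral sequence with two estimates for local cohomology, one obtained from a recurrence argument in the Zariski topology and the other from a bound on slopes.
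\end{abstract}

\section{Regularity properties of graded algebras}

The two properties studied in this paper are expressed through the modules $\Ext^i_R(M,R)$. Our terminology follows \cite{Bj} and \cite{Le}.

Let $R$ be a left and right noetherian algebra over a field $\kk$. The \emph{grade} of a finitely generated left or right module $M$ is
\[
j(M)=\inf\{\,i \mid \Ext^i_R(M,R)\neq 0\,\}.
\]
The \emph{Auslander condition} asks that $j(N)\geqslant i$ for every such $M$, every $i$ and every submodule $N$ of $\Ext^i_R(M,R)$. An algebra satisfying it is \emph{Auslander--Gorenstein} if it has finite injective dimension on both sides, and \emph{Auslander regular} if it has finite global dimension. The algebra is \emph{Cohen--Macaulay} if $j(M)+\GK M=\GK R<\infty$ for all finitely generated $M\neq0$.

These properties are among the hypotheses of the catenarity theorem of Goodearl and Lenagan \cite{GL}. They are usually established by lifting them from an associated graded algebra. Bj\"ork \cite{Bj} does this for ordinary filtrations, and G\'omez Torrecillas \cite{GT} does it for multi-filtrations, obtaining them for the quantized enveloping algebras. Such arguments leave open which graded algebras have the two properties in the first place.

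A graded algebra $A=\bigoplus_{n\geqslant0}A_n$ is \emph{connected} if $A_0=\kk$. A noetherian connected algebra is \emph{Artin--Schelter Gorenstein} (AS Gorenstein) \emph{of dimension $d$} if, on both sides, it has injective dimension $d$ and
\[
\Ext^i_A(\kk,A)=0\quad(i\neq d),\qquad \Ext^d_A(\kk,A)\cong\kk(\ell)
\]
for some $\ell\in\mathbb Z$. It is \emph{AS regular} if its global dimension is also finite \cite{AS}. Levasseur proved that a connected Auslander regular algebra of finite Gelfand--Kirillov dimension is AS regular \cite[Theorem 6.3]{Le}. It is a long-standing question whether, conversely, every noetherian AS regular algebra is Auslander regular and Cohen--Macaulay. See \cite{Ro} for a survey and \cite[\S2]{LZ} for a recent mention.

The answer is affirmative in dimension three, by work of Artin, Tate and Van den Bergh \cite{ATV} and of Levasseur \cite{Le}. It is affirmative in every dimension for PI algebras \cite{StZ} and for algebras with enough normal elements \cite{Zh}. In dimension four there is no classification, and the two properties have been checked family by family, as in \cite{LPWZ} and \cite{ZZ}. They appear as hypotheses in the general theory of line modules \cite{LS,SV}.

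We settle the question for algebras of dimension four generated in degree one (Theorem \ref{main}). The noetherian property remains a hypothesis, and in higher dimension we only treat algebras with a sufficiently long regular normal sequence (Corollary \ref{normal}). Generation in degree one is used solely through the following familiar observation.

\begin{proposition}\label{descartes}
If $A$ is a noetherian AS regular algebra of dimension four generated in degree one, then $\GK A\leqslant4$.
\end{proposition}

\begin{proof}
The dual of the minimal resolution of $\kk$ is the minimal resolution of $\kk(\ell)$ on the other side. Hence the Hilbert series of $A$ is $1/p(t)$, with
\[
p(t)=1-gt+r(t)-gt^{\ell-1}+t^{\ell},
\]
where $g=\dim A_1$ and $r(t)$ is a combination of $t^2,\dots,t^{\ell-2}$ with nonnegative coefficients. By Descartes' rule of signs, $1$ is a root of $p$ of multiplicity at most four. This multiplicity is $\GK A$, by Theorem \ref{hilbert} below.
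\end{proof}

\section{Hilbert series and duality}

From here until Theorem \ref{gorenstein} we assume:
\begin{quote}
(H) $B$ is an AS Gorenstein algebra of dimension four with $\GK B\leqslant4$, and $B$ is a graded factor ring of a noetherian AS regular algebra $A$.
\end{quote}
The dimension of $A$ is arbitrary, and $A=B$ is allowed. Modules are graded and finitely generated, unless they are constructed as direct limits. Since (H) is left-right symmetric, each statement below holds on both sides. We write
\[
\mm=B_{\geqslant1},\qquad E^iM=\Ext^i_B(M,B),\qquad h_M(t)=\sum_n(\dim M_n)t^n,
\]
and $M(n)_j=M_{n+j}$. The Gelfand--Kirillov dimension of a module depends only on its Hilbert function, and we use the same notation for the growth of a graded subspace. The inequality $\GK M\leqslant0$ means that $M$ is finite-dimensional.

We need two known theorems. The first is in \cite[\S2]{ATV} and \cite[\S2]{SZ}.

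\begin{theorem}\label{hilbert}
Let $A$ be a noetherian connected algebra of finite global dimension. Then $h_A=1/p$, where $p\in\mathbb Z[t]$ and all zeros of $p$ are roots of unity. Every module $M$ has $h_M=q/p$ with $q\in\mathbb Z[t^{\pm1}]$. The order of the pole of $h_M$ at $t=1$ is $\GK M$, and no pole on the unit circle has greater order.
\end{theorem}

This applies to $B$-modules. Thus $\GK$ is exact, and a module with $\GK M=1$ has an eventually periodic Hilbert function. If $m\geqslant1$ and $\GK M\leqslant m$, put
\[
e_m(M)=\lim_{t\to1}(1-t)^mh_M(t).
\]
This multiplicity is additive and nonnegative, and it is positive exactly when $\GK M=m$. Its values lie in a discrete subgroup of $\mathbb Q$.

The second theorem concerns the local cohomology modules
\[
H^i_\mm(M)=\varinjlim_s\Ext^i_B(B/B_{\geqslant s},M).
\]
For its first assertion see \cite{Ye}, \cite[Theorem 5.1]{VdB} or \cite{Jo}, and for the second see \cite[Lemma 8.2]{AZ}.

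\begin{theorem}[Local duality]\label{duality}
Over an AS Gorenstein algebra $C$ of dimension $d$, the graded dual $H^i_\mm(M)^*$ is isomorphic to $\Ext_C^{d-i}(M,C)(-\ell)$, twisted by a fixed graded automorphism of $C$. The local cohomology of a module over a graded factor ring of $C$ is the same whether it is computed over $C$ or over the factor ring.
\end{theorem}

The next formula is standard; compare \cite[\S2]{ATV} and \cite{JZ}.

\begin{proposition}\label{euler}
Every $B$-module $M$ satisfies
\begin{equation}\label{eq:euler}
\sum_{i=0}^4(-1)^ih_{E^iM}(t)=t^{-\ell}h_M(t^{-1}).
\end{equation}
Consequently:
\begin{enumerate}[(a)]
\item If all but one of $M,E^0M,\dots,E^4M$ have Gelfand--Kirillov dimension at most $m$, then so does the remaining one.
\item If they all have Gelfand--Kirillov dimension at most $m$, with $m\geqslant1$, then $\sum_i(-1)^ie_m(E^iM)=(-1)^me_m(M)$.
\item If $M$ is infinite-dimensional and $E^jM$ is finite-dimensional for all $j\neq i$, then $\GK M\equiv i\pmod2$.
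\end{enumerate}
\end{proposition}

\begin{proof}
Let $d_A$ and $\ell_A$ be the invariants of $A$, and write $h_M=q\,h_A$. Dualizing a finite free $A$-resolution of $M$ gives
\[
\sum_i(-1)^ih_{\Ext^i_A(M,A)}(t)=q(t^{-1})h_A(t).
\]
For $M=\kk$ this reads $p(t^{-1})h_A(t)=(-1)^{d_A}t^{-\ell_A}$. So in general the right-hand side equals $(-1)^{d_A}t^{-\ell_A}h_M(t^{-1})$. Local duality over $A$ turns this into $\sum_i(-1)^ih_{H^i_\mm(M)^*}(t)=h_M(t^{-1})$, and local duality over $B$ gives \eqref{eq:euler}. The three consequences follow by comparing poles at $t=1$.
\end{proof}

For each $m$ there is a largest graded right ideal $J_m$ of $B$ with $\GK J_m\leqslant m$. It is stable under left multiplication, so it is an ideal. By symmetry it is also the largest such left ideal. If $\GK M\leqslant m$, every homomorphism $M\to B$ sends the generators of $M$ into $J_m$. Hence
\begin{equation}\label{eq:hom}
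\GK E^0M\leqslant\GK M.
\end{equation}
By Theorem \ref{duality}, $E^4M$ is finite-dimensional, and it vanishes exactly when $M$ has no nonzero finite-dimensional submodule. If $M$ is finite-dimensional, then $E^iM=0$ for $i<4$.

Since $B$ has finite injective dimension, there is a biduality spectral sequence \cite[\S2]{Le}. Its second page has $E^pE^qM$ in position $(p,q)$, for $0\leqslant p,q\leqslant4$, and its differentials are
\[
d_r\colon (p,q)\longrightarrow(p+r,\;q+r-1)\qquad(r\geqslant2).
\]
The limit terms vanish for $p\neq q$, and the diagonal ones are the factors of a filtration of $M$.

\begin{lemma}\label{ss}
Let $M$ be a $B$-module.
\begin{enumerate}[(a)]
\item $E^1E^3M$ is finite-dimensional.
\item There is a map $E^0E^2M\to E^2E^3M$ with finite-dimensional cokernel, and a map $E^1E^2M\to E^3E^3M$ with finite-dimensional kernel.
\item If $E^0M=0$, then $E^2E^1M$ and $E^3E^1M$ are finite-dimensional. If also $E^1M=0$, then $E^3E^2M$ is finite-dimensional.
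\item If $j=j(M)<4$, then $E^jM$ is infinite-dimensional.
\end{enumerate}
\end{lemma}

\begin{proof}
The terms with $p=4$ or $q=4$ are finite-dimensional, and we disregard them in (a), (b) and (c). Then no differential enters or leaves $(1,3)$. The only differential touching $(2,3)$ comes from $(0,2)$, and the only one touching $(1,2)$ goes to $(3,3)$. This proves (a) and (b). No differential leaves $(2,1)$, $(3,1)$ or $(3,2)$, and those entering come from positions with smaller $q$. This proves (c).

For (d), if $E^jM$ were finite-dimensional, then $E^4E^jM$ would be nonzero. No differential enters or leaves $(4,j)$, so this term would survive off the diagonal.
\end{proof}

As $B$ is not assumed to be a domain, we need a substitute for regular elements.

\begin{definition}
Let $I$ be a graded ideal with $\GK B/I=m\geqslant1$. A homogeneous element $x\in\mm$ is \emph{$I$-generic} if it is regular modulo every prime $P\supseteq I$ with $\GK B/P=m$. For $I=0$ we say \emph{generic}.
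\end{definition}

\begin{lemma}\label{generic}
Let $I$ and $m$ be as above.
\begin{enumerate}[(a)]
\item Every graded one-sided ideal $L$ with $\GK B/(L+I)<m$ contains an $I$-generic element.
\item If $x$ is $I$-generic and $X$ is a $B/I$-module, then the kernel of multiplication by $x$ on $X$ has Gelfand--Kirillov dimension at most $m-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The primes $P_1,\dots,P_r$ in the definition are minimal over $I$ \cite[Proposition 3.15]{KL}, so they are graded and finite in number. Suppose $L$ is a right ideal. A prime noetherian ring embeds in a finite direct sum of copies of any of its nonzero right ideals. So every nonzero right ideal of $B/P_i$ has dimension $m$, and the image of $L$ in $B/P_i$ is essential. So is the image of the ideal $I_i=\mm\cap\bigcap_{j\neq i}P_j$.

An essential graded right ideal of a prime noetherian graded ring contains a homogeneous regular element \cite{GS}. Choose homogeneous $c_i\in L$ and $c_i'\in I_i$, both regular modulo $P_i$. Then $x=\sum_i(c_ic_i')^{k_i}$ has the required properties, once the $k_i\geqslant1$ are chosen to make it homogeneous.

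(b) After filtering $X$, we may assume that it is a right module over $R=B/P$, with $P$ minimal over $I$. There is nothing to prove if $\GK R<m$. Otherwise $x$ is regular in $R$, so $\GK R/xR<m$. A homogeneous element of $X$ killed by $x$ then lies in the largest submodule of dimension less than $m$.
\end{proof}

If $\GK B=4$ and $x$ is generic, then both annihilators of $x$ have dimension at most three. By counting Hilbert series, so do $B/xB$ and $B/Bx$. Whatever the value of $\GK B\leqslant 4$, there is therefore a homogeneous $x\in\mm$ with
\begin{equation}\label{eq:x}
\GK B/xB\leqslant3,\qquad\GK B/Bx\leqslant3.
\end{equation}

\section{Local cohomology in dimensions one and three}

This section contains the two estimates on which the main theorem depends. Both concern $E^3M$, which is dual to $H^1_\mm(M)$. For a right module $M$ with no nonzero finite-dimensional submodule, put
\[
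\widetilde M=\varinjlim_s\Hom_B(B_{\geqslant s},M).
\]
The maps in this direct system are injective, $\widetilde M$ has no nonzero finite-dimensional submodule, and there is an exact sequence
\[
0\to M\to\widetilde M\to H^1_\mm(M)\to0.
\]
By Theorem \ref{duality}, each $\widetilde M_n$ is finite-dimensional, $\widetilde M_n=M_n$ for $n\gg0$, and $\dim\widetilde M_{-n}=\dim(E^3M)_{n-\ell}$ for $n\gg0$.

The first estimate says that a module of bounded growth can always be continued indefinitely into negative degrees.

\begin{proposition}\label{points}
If $\GK N=1$, then $E^3N$ is infinite-dimensional.
\end{proposition}

\begin{proof}
Factoring out a finite-dimensional submodule does not change $H^1_\mm(N)$. So we may assume that $N$ is a right module with no nonzero finite-dimensional submodule. We must show that $\widetilde N$ is not bounded below.

Let $w$ bound the degrees occurring in $\Tor_1^B(\kk,\kk)$ and $\Tor_2^B(\kk,\kk)$. For $s\geqslant1$ put $X_s=B_{\geqslant s}(s)$. We have
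\[
\Tor_i^B(X_s,\kk)\cong\Tor_{i+1}^B(B/B_{\geqslant s},\kk)(s),
\]
and the composition factors of $B/B_{\geqslant s}$ lie in degrees less than $s$. Hence $X_s$ has a finite presentation whose generators and relations lie in degrees between $0$ and $w$. The bound $w$ does not depend on $s$.

Choose $\rho\geqslant1$ and $i_0$ such that $N_{i_0}\neq0$ and $\dim N_{i+\rho}=\dim N_i$ for all $i\geqslant i_0$. Put $\Sigma=\{i_0,i_0+\rho,i_0+2\rho,\dots\}$. Fix homogeneous algebra generators of $B$ and a basis of each $N_j$. For $i\in\Sigma$, the matrices by which the generators act between the spaces $N_i,\dots,N_{i+w}$ form a point $\xi_i$ of an affine space $\kk^D$ that is independent of $i$.

Use the presentation of $X_s$ to compute
\[
\Hom_B(B_{\geqslant s},N)_{i-s}=\Hom_B(X_s,N(i))_0 .
\]
Only $N_i,\dots,N_{i+w}$ are involved. So this space is the kernel of $\Theta_s(\xi_i)$, where $\Theta_s$ is a matrix of polynomial functions on $\kk^D$ that does not depend on $i\in\Sigma$. The set
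\[
Z_s=\{\xi\in\kk^D\mid\Theta_s(\xi)\text{ is not injective}\}
\]
is Zariski closed.

Let $s$ be a positive multiple of $\rho$. If $i\in\Sigma$ and $i\geqslant i_0+s$, then $N_{i-s}\neq0$. A nonzero $v\in N_{i-s}$ gives a nonzero homomorphism $B_{\geqslant s}\to N$, $b\mapsto vb$. Thus $\xi_i\in Z_s$ for all such $i$.

The Zariski closures of the sets $\{\xi_i\mid i\in\Sigma,\ i\geqslant n\}$ decrease as $n$ grows, so they stabilize. Hence there is $j\in\Sigma$ such that $\xi_j$ belongs to all of them. It follows that $\xi_j\in Z_s$ for every positive multiple $s$ of $\rho$. For all these $s$,
\[
0\neq\Hom_B(B_{\geqslant s},N)_{j-s}\subseteq\widetilde N_{j-s}.\qedhere
\]
\end{proof}

For the second estimate we also use the next coefficient of the Hilbert series. When $\GK M\leqslant3$, write $e(M)=e_3(M)$ and
\[
h_M(t)=\frac{e(M)}{(1-t)^3}+\frac{f(M)}{(1-t)^2}+O\Big(\frac1{1-t}\Big).
\]
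The function $f$ is additive and vanishes on finite-dimensional modules. It equals $e_2\geqslant0$ on modules with $\GK M\leqslant2$, and
\begin{equation}\label{eq:shift}
f(M(n))=f(M)+n\,e(M).
\end{equation}
The following lemma is an elementary analogue of the boundedness of slopes of subsheaves and quotient sheaves (see \cite[\S1.7]{HL}).

\begin{lemma}\label{slope}
If $\GK M\leqslant3$, then $f$ is bounded above on the submodules of $M$ and bounded below on its factor modules.
\end{lemma}

\begin{proof}
By additivity it suffices to treat submodules $M'$. We use induction on $e(M)$. If some submodule $M_1$ has $0<e(M_1)<e(M)$, the bound follows from
\[
f(M')=f(M'\cap M_1)+f\big((M'+M_1)/M_1\big).
\]
Otherwise $e(M')=0$ or $e(M/M')=0$ for every $M'$. In the first case $f(M')\leqslant f(M_0)$, where $M_0$ is the largest submodule of dimension at most two. In the second case $f(M')\leqslant f(M)$.
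\end{proof}

\begin{proposition}\label{surfaces}
If every nonzero submodule of $M$ has Gelfand--Kirillov dimension three, then $\GK E^3M\leqslant1$.
\end{proposition}

\begin{proof}
Let $M$ be a right module and choose $x$ as in \eqref{eq:x}. Suppose that $n\geqslant0$ and that $v\in\widetilde M_{-n}$ is nonzero with $vx=0$. Then $vB\cong C(n)$ for a factor module $C$ of $B/xB$. For $r\gg0$, the module $(vB)_{\geqslant r}$ is a nonzero submodule of $M$. Hence $e(C)\geqslant\varepsilon$, where $\varepsilon>0$ is a lower bound for the positive values of $e$.

By Lemma \ref{slope} there are constants $b,b'$, depending only on $M$ and $x$, with $f(vB)\leqslant b$ and $f(C)\geqslant b'$. Now \eqref{eq:shift} gives
\[
b\geqslant f(C)+n\,e(C)\geqslant b'+n\varepsilon,
\]
so $n$ is bounded. Therefore multiplication by $x$ maps $\widetilde M_{-n}$ injectively into $\widetilde M_{-n+\deg x}$ for all large $n$. It follows that $\dim\widetilde M_{-n}$ is bounded for $n\geqslant0$, and so $E^3M$ has a bounded Hilbert function.
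\end{proof}

We shall apply Proposition \ref{surfaces} through the following inequality.

\begin{proposition}\label{inequality}
Suppose that $T$, $E^2T$ and $E^3T$ have Gelfand--Kirillov dimension at most three. Then $\GK E^1T\leqslant3$ and $e(T)\leqslant e(E^1T)$.
\end{proposition}

\begin{proof}
Let $T'$ be the largest submodule of $T$ with $\GK T'\leqslant2$, and put $T''=T/T'$. Then $E^4T''=0$, and $\GK E^3T''\leqslant1$ by Proposition \ref{surfaces}. The exact sequence
\[
E^2T\to E^2T'\to E^3T''\to E^3T\to E^3T'\to0
\]
shows that $E^2T'$ and $E^3T'$ have dimension at most three, and that
\[
e(E^2T')\leqslant e(E^2T),\qquad e(E^3T')=e(E^3T).
\]
By \eqref{eq:hom}, $\GK E^0T'\leqslant2$. Proposition \ref{euler}(a),(b), applied to $T'$, gives $\GK E^1T'\leqslant3$ and
\[
e(E^2T')=e(E^1T')+e(E^3T').
\]
Combining these relations we get $e(E^3T)\leqslant e(E^2T)$.

Now apply \eqref{eq:hom} and Proposition \ref{euler}(a),(b) to $T$. We obtain $\GK E^1T\leqslant3$ and
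\[
e(E^1T)=e(T)+e(E^0T)+e(E^2T)-e(E^3T)\geqslant e(T).\qedhere
\]
\end{proof}

\section{A Cohen--Macaulay theorem and the regularity of four-dimensional algebras}

Call a module \emph{small} if its Gelfand--Kirillov dimension is at most three. We first show that $B$ has no nonzero small one-sided ideal. For regular algebras this amounts to the theorem of Artin, Tate and Van den Bergh that they are domains in dimension four \cite[Theorem 3.9]{ATV}. The idea of viewing the largest small ideal as a second syzygy comes from their work.

\begin{lemma}\label{ideal}
Let $N$ be a graded ideal of $B$, regarded as a right module. If $\GK N\leqslant2$, $E^2N$ is finite-dimensional and $E^3N=E^4N=0$, then $N=0$.
\end{lemma}

\begin{proof}
Let $N_1$ be the largest submodule of $N$ with $\GK N_1\leqslant1$. Since $E^4(N/N_1)=0$, the long exact sequence gives $E^3N_1=0$. So $N_1$ is finite-dimensional by Proposition \ref{points}, and $E^4N=0$ forces $N_1=0$.

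Suppose $N\neq0$, so that $\GK N=2$. Let $I$ be the left annihilator of $N$. As $N$ is finitely generated on the right, the left module $B/I$ embeds in a finite direct sum of shifts of $N$. As $N$ is also a finitely generated left $B/I$-module, $\GK B/I=2$.

By Lemma \ref{generic} there is an $I$-generic element $x$, and the kernel of left multiplication by $x$ on $N$ has dimension at most one. This kernel is a right submodule of $N$, so it is zero. We obtain an exact sequence of right modules
\[
0\to N(-\deg x)\to N\to N/xN\to0.
\]
It shows that $\GK N/xN=1$, and that $E^3(N/xN)$ is a quotient of a shift of $E^2N$. This contradicts Proposition \ref{points}.
\end{proof}

\begin{proposition}\label{pure}
We have $\GK B=4$, and $E^0M=0$ for every small module $M$.
\end{proposition}

\begin{proof}
Lemma \ref{ideal}, applied to $N=B$, gives $\GK B\geqslant3$. By Proposition \ref{euler}(c), $\GK B$ is even, so it is four.

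It remains to show that $J=J_3$ is zero. Let $I$ be the left annihilator of $J$. As in the last proof, $B/I$ is small, so $I$ contains a generic element $x$. The right annihilator of $x$ is small and contains $J$, so it equals $J$. Thus $J$ is a second syzygy of $Y=B/xB$. Up to shifts,
\[
E^iJ\cong E^{i+2}Y\quad(i\geqslant1),\qquad\text{and}\qquad E^2Y\text{ is a quotient of }E^0J.
\]
In particular $E^2J$ is finite-dimensional and $E^3J=E^4J=0$. By Proposition \ref{inequality}, the module $Z=E^3Y$, which is a shift of $E^1J$, is small and satisfies $e(J)\leqslant e(Z)$.

We check that Proposition \ref{inequality} also applies to $Z$. By \eqref{eq:hom}, the modules $E^0J$, $E^2Y$, $E^0E^2Y$ and $E^0Z$ are small. By Lemma \ref{ss}(a),(b), $E^1Z$ is finite-dimensional and $E^2Z$ is small. Then $E^3Z$ is small by Proposition \ref{euler}(a). Therefore
\[
e(J)\leqslant e(Z)\leqslant e(E^1Z)=0.
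\]
So $\GK J\leqslant2$, and Lemma \ref{ideal} gives $J=0$.
\end{proof}

If $B$ is a domain, the next statement is clear, because $E^iM$ is a torsion module for $i\geqslant1$.

\begin{proposition}\label{small}
The module $E^iM$ is small for every $M$ and every $i\geqslant1$.
\end{proposition}

\begin{proof}
Suppose first that $M$ is a small right module. By Lemma \ref{generic}(a), each homogeneous element of $M$ is killed by a generic element. Generic elements are regular, by Lemma \ref{generic}(b) and Proposition \ref{pure}. So there is an exact sequence $0\to K\to F\to M\to0$, where $F$ is a finite direct sum of shifts of modules $B/xB$ with $x$ regular. The modules $K$ and $E^iF$ are all small. Starting from Proposition \ref{pure}, the exact sequences $E^{i-1}K\to E^iM\to E^iF$ show by induction on $i$ that every $E^iM$ is small. Hence the functors $E^i$ are defined on the quotient categories of left and right modules by the small ones.

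Next let $P$ be a graded prime such that $R=B/P$ is not small. By the graded Goldie theorem \cite{GS}, the localization of $R$ at its homogeneous regular elements is graded simple artinian. The $R$-modules that it kills are the small ones. So, modulo small modules, every right $R$-module is a direct sum of shifts of one simple object. Thus the set
\[
S=\{\,q\mid E^qX\text{ is not small}\,\}
\]
is the same for all right $R$-modules $X$ that are not small. It is nonempty by Proposition \ref{euler}(a).

By Theorem \ref{duality}, the local cohomology of the right module $R$ is annihilated by $P$. Hence all the left modules $E^qR$ are annihilated by a single prime $P'$, the image of $P$ under a graded automorphism. Let $S'$ be the set defined in the same way for left $B/P'$-modules. Then $E^pE^qR$ fails to be small exactly when $(p,q)\in S'\times S$.

Consider the biduality spectral sequence of $R$ modulo small modules. Its differentials increase both coordinates, so the terms in positions $(\max S',\min S)$ and $(\min S',\max S)$ survive. Both must lie on the diagonal. This forces $S$ to consist of a single integer, which is even by Proposition \ref{euler}(b). Therefore $E^1X$ is small for every right $R$-module $X$.

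Every $B$-module has a finite filtration whose factors are annihilated by graded primes. So $E^1M$ is small for every $M$. Applying this to the syzygies of $M$ gives the result for all $i\geqslant1$.
\end{proof}

\begin{proposition}\label{bounds}
Let $M\neq0$ be a $B$-module. Then:
\begin{enumerate}[(a)]
\item $\GK E^iM\leqslant4-i$ for all $i$;
\item $j(M)+\GK M=4$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The cases $i=0,1,4$ are already known.

Let $T=E^3M$. By Propositions \ref{small} and \ref{pure}, $E^0T=0$ and $E^0E^2M=0$. Then $E^1T$ and $E^2T$ are finite-dimensional, by Lemma \ref{ss}(a),(b). Proposition \ref{inequality} gives $e(T)=0$, so $\GK T\leqslant2$. By Proposition \ref{euler}(c), $T$ is finite-dimensional or has odd dimension. Hence $\GK E^3M\leqslant1$.

Now let $T=E^2M$. By Lemma \ref{ss}(b) and the case just proved, $\GK E^1T\leqslant1$. Proposition \ref{inequality} gives $e(T)=0$, that is, $\GK E^2M\leqslant2$.

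(b) Part (a) and Proposition \ref{euler}(a) give $\GK M\leqslant4-j(M)$. For the opposite inequality we must show that $E^iM=0$ when $i<4-\GK M$. This is known for $i=0$ by Proposition \ref{pure}, and for $i=3$ because $M$ is then finite-dimensional.

Let $\GK M\leqslant2$ and put $N=E^1M$. By (a) and Proposition \ref{euler}(a), $\GK N\leqslant2$. Hence $E^0N=0$, while $E^2N$ and $E^3N$ are finite-dimensional by Lemma \ref{ss}(c). Proposition \ref{euler}(c) excludes $\GK N=2$, and Proposition \ref{points} excludes $\GK N=1$. So $N$ is finite-dimensional, and $N=0$ by Lemma \ref{ss}(d).

Finally let $\GK M\leqslant1$, so that $E^0M=E^1M=0$, and put $N=E^2M$. By (a) and Proposition \ref{euler}(a), $\GK N\leqslant1$. By Lemma \ref{ss}(c), $E^3N$ is finite-dimensional. So $N$ is finite-dimensional by Proposition \ref{points}, and again $N=0$ by Lemma \ref{ss}(d).
\end{proof}

We now drop the standing hypothesis (H). The conclusions below refer to all finitely generated modules, graded or not.

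\begin{theorem}\label{gorenstein}
Let $B$ be an AS Gorenstein algebra of dimension $d\leqslant4$ that is a graded factor ring of a noetherian AS regular algebra, and suppose that $\GK B\leqslant d$. Then $\GK B=d$, and $B$ is Auslander--Gorenstein and Cohen--Macaulay.

The same conclusions hold for every algebra $R$ with an exhaustive ascending $\mathbb N$-filtration such that $\gr R\cong B$. If $B$ has finite global dimension, then $R$ is Auslander regular.
\end{theorem}

\begin{proof}
The polynomial ring $B'=B[z_1,\dots,z_{4-d}]$ satisfies (H). For a graded $B$-module $M$, the Rees lemma identifies $\Ext^i_B(M,B)$ with a shift of $\Ext_{B'}^{i+4-d}(M,B')$. So Proposition \ref{bounds} gives
\[
\GK\Ext^i_B(M,B)\leqslant d-i,\qquad j(M)+\GK M=d
\]
for nonzero finitely generated graded $M$. Taking $M=B$ we get $\GK B=d$. A nonzero graded submodule of $\Ext^i_B(M,B)$ has dimension at most $d-i$, and hence grade at least $i$. Thus graded modules satisfy the Auslander condition. By Ekstr\"om's theorem \cite{Ek} (see \cite[Theorem 3.1]{Le}), $B$ is Auslander--Gorenstein.

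Now let $\gr R\cong B$. This includes $R=B$ with its degree filtration. By \cite[\S\S3--4]{Bj}, $R$ is Auslander--Gorenstein, it is Auslander regular if $B$ is, and $j(M)=j(\gr M)$ for every good filtration of a finitely generated $R$-module $M$. Also $\GK M=\GK\gr M$ by \cite[Proposition 6.6]{KL}. So $R$ is Cohen--Macaulay with $\GK R=d$.
\end{proof}

\begin{corollary}\label{normal}
Let $A$ be a noetherian AS regular algebra of dimension $d\geqslant4$ with $\GK A\leqslant d$. If $A$ has a regular normal sequence of $d-4$ homogeneous elements of positive degree, then $A$ is Auslander regular and Cohen--Macaulay. In particular, for $d=5$ one regular normal element suffices.
\end{corollary}

\begin{proof}
The factor ring by the sequence is AS Gorenstein of dimension four, by the Rees lemma. Its Hilbert series shows that its Gelfand--Kirillov dimension is at most four. By Theorem \ref{gorenstein} it is Auslander--Gorenstein and Cohen--Macaulay. Both properties lift along a homogeneous regular normal element of positive degree \cite[Theorem 5.10]{Le}.
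\end{proof}

\begin{theorem}\label{main}
Let $A$ be a noetherian AS regular algebra of dimension four over an arbitrary field. If $A$ is generated in degree one, or more generally if $\GK A\leqslant4$, then $A$ is Auslander regular and Cohen--Macaulay. So is every $\mathbb N$-filtered algebra whose associated graded algebra is $A$.
\end{theorem}

\begin{proof}
By Proposition \ref{descartes}, $\GK A\leqslant4$ in either case. Apply Theorem \ref{gorenstein} with $B=A$.
\end{proof}

Thus the Auslander and Cohen--Macaulay hypotheses in \cite{LS} and \cite{SV} hold for every noetherian AS regular algebra of dimension four generated in degree one. Likewise, condition (4) of the lifting theorem for multi-filtrations \cite[Teorema 4.3]{GT} holds whenever the algebra $\gr(\Lambda)$ appearing there is AS regular of dimension four.

The bound on $\GK A$ in Theorem \ref{main} is necessary for the Cohen--Macaulay property, since $j(\kk)=4$. We do not know whether it can fail for a noetherian AS regular algebra of dimension four with generators in several degrees.

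\begin{thebibliography}{99}

\bibitem{AS} M. Artin and W. Schelter, \emph{Graded algebras of global dimension 3}, Adv. Math. \textbf{66} (1987), 171--216.

\bibitem{ATV} M. Artin, J. Tate and M. Van den Bergh, \emph{Modules over regular algebras of dimension 3}, Invent. Math. \textbf{106} (1991), 335--388.

\bibitem{AZ} M. Artin and J. J. Zhang, \emph{Noncommutative projective schemes}, Adv. Math. \textbf{109} (1994), 228--287.

\bibitem{Bj} J.-E. Bj\"ork, \emph{The Auslander condition on Noetherian rings}, Lecture Notes in Math. \textbf{1404}, Springer, 1989, 137--173.

\bibitem{Ek} E. K. Ekstr\"om, \emph{The Auslander condition on graded and filtered Noetherian rings}, Lecture Notes in Math. \textbf{1404}, Springer, 1989, 220--245.

\bibitem{GT} J. G\'omez Torrecillas, \emph{Re-filtraci\'on y propiedades de regularidad de anillos multi-filtrados}, manuscript (2000), posted on arXiv in December 2013.

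\bibitem{GL} K. R. Goodearl and T. H. Lenagan, \emph{Catenarity in quantum algebras}, J. Pure Appl. Algebra \textbf{111} (1996), 123--142.

\bibitem{GS} K. R. Goodearl and J. T. Stafford, \emph{The graded version of Goldie's theorem}, Contemp. Math. \textbf{259} (2000), 237--240.

\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{Jo} P. J{\o}rgensen, \emph{Local cohomology for non-commutative graded algebras}, Comm. Algebra \textbf{25} (1997), 575--591.

\bibitem{JZ} P. J{\o}rgensen and J. J. Zhang, \emph{Gourmet's guide to Gorensteinness}, Adv. Math. \textbf{151} (2000), 313--345.

\bibitem{KL} G. R. Krause and T. H. Lenagan, \emph{Growth of algebras and Gelfand--Kirillov dimension}, revised ed., Amer. Math. Soc., 2000.

\bibitem{Le} T. Levasseur, \emph{Some properties of non-commutative regular graded rings}, Glasgow Math. J. \textbf{34} (1992), 277--300.

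\bibitem{LS} T. Levasseur and S. P. Smith, \emph{Modules over the 4-dimensional Sklyanin algebra}, Bull. Soc. Math. France \textbf{121} (1993), 35--90.

\bibitem{LZ} H. Li and R. Zhu, \emph{Pertinency, prime smash products, and Auslander isomorphisms for graded algebras}, arXiv:2612.03241.

\bibitem{LPWZ} D.-M. Lu, J. H. Palmieri, Q.-S. Wu and J. J. Zhang, \emph{Regular algebras of dimension 4 and their $A_\infty$-Ext-algebras}, Duke Math. J. \textbf{137} (2007), 537--584.

\bibitem{Ro} D. Rogalski, \emph{Artin--Schelter regular algebras}, arXiv:2307.03174.

\bibitem{SV} B. Shelton and M. Vancliff, \emph{Schemes of line modules I}, J. London Math. Soc. \textbf{65} (2002), 575--590.

\bibitem{StZ} J. T. Stafford and J. J. Zhang, \emph{Homological properties of (graded) Noetherian PI rings}, J. Algebra \textbf{168} (1994), 988--1026.

\bibitem{SZ} D. R. Stephenson and J. J. Zhang, \emph{Growth of graded Noetherian rings}, Proc. Amer. Math. Soc. \textbf{125} (1997), 1593--1605.

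\bibitem{VdB} M. Van den Bergh, \emph{Existence theorems for dualizing complexes over non-commutative graded and filtered rings}, J. Algebra \textbf{195} (1997), 662--679.

\bibitem{Ye} A. Yekutieli, \emph{Dualizing complexes over noncommutative graded algebras}, J. Algebra \textbf{153} (1992), 41--84.

\bibitem{Zh} J. J. Zhang, \emph{Connected graded Gorenstein algebras with enough normal elements}, J. Algebra \textbf{189} (1997), 390--405.

\bibitem{ZZ} J. J. Zhang and J. Zhang, \emph{Double extension regular algebras of type (14641)}, J. Algebra \textbf{322} (2009), 373--409.

\end{thebibliography}

\end{document}
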